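\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{parameters}{Parameter Relation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\msb}{\mathsf{top}}
\newcommand{\Setup}{\mathsf{Setup}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Sim}{\mathsf{Sim}}
\newcommand{\pp}{\mathsf{pp}}
\newcommand{\ct}{\mathsf{ct}}
\newcommand{\pk}{\mathsf{pk}}
\newcommand{\NC}{\mathsf{NC}}

\title{Functional Encryption from Bilinear Maps and LWE\\ via Sparse Noisy Linear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

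\begin{document}
\maketitle

\begin{abstract}
We construct collusion-resistant public-key functional encryption for all polynomial-size circuits from bilinear maps and learning with errors (LWE) alone. Earlier constructions from well-studied assumptions need bilinear maps, learning parity with noise (LPN) over large fields, and a pseudorandomness assumption of constant locality. Our scheme comes from a new indistinguishability obfuscator. Assume that the decisional linear problem is subexponentially hard and that LWE in dimension $L$ is $2^{L^\beta}$-hard. Then a circuit $C$ on $\ell$ input bits can be obfuscated, at security parameter $\kappa$, in time $\poly(|C|,\kappa)\cdot 2^{O(\ell^\theta)}$ in two settings:
\begin{enumerate}
\item If $\beta>1/2$, for every $\theta\in(\frac1{2\beta},1)$.
\item If $\beta>1/3$ and large-field LPN is also subexponentially hard, for every $\theta\in(\frac1{3\beta},1)$.
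\end{enumerate}
This is polynomial time for inputs of length up to $(\log\kappa)^{1/\theta}$, which suffices for functional encryption. We do not obtain polynomial-time obfuscation for inputs of arbitrary length.

Our starting point is the dense-to-sparse reduction of Bangachev, Bresler, Tiegel and Vaikuntanathan, which rewrites an LWE equation as a sum of $k$ lookups in a random table. The top bit of such a sum usually agrees with a polynomial of degree about $\sqrt{k}$, and a bilinear map can repair the exceptions.
\end{abstract}

\section{Introduction}

Functional encryption (FE) lets the owner of a master key issue a key for a circuit $f$. This key extracts $f(x)$ from an encryption of $x$ and should give no further information \cite{BSW11}. Three goals of increasing strength have shaped the area:
\begin{itemize}
\item[] \textbf{(Bounded collusion)} Security holds for a number of keys fixed in advance.
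\item[] \textbf{(Collusion resistance)} A single scheme is secure for any polynomial number of keys.
\item[] \textbf{(Obfuscation)} Equivalent circuits of equal size can be made indistinguishable.
\end{itemize}
Public-key encryption is enough for the first goal \cite{GVW12}. The second is far more powerful, and with subexponential security it implies the third \cite{AJ15,BV15}. Much of public-key cryptography rests on bilinear maps or on LWE. We show that the two together give collusion resistance.

\begin{theorem}[Informal, see Theorem~\ref{thm:io} and Corollary~\ref{cor:fe}]
Suppose that the decisional linear problem (DLIN) is subexponentially hard in bilinear groups, and that $L$-dimensional LWE is $2^{L^\beta}$-hard for some $\beta>1/2$. Then there is adaptively secure, collusion-resistant public-key FE for all polynomial-size circuits.
\end{theorem}

\subsection{Known Constructions}

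\subsubsection{From Lattices or Bilinear Maps}
LWE gives single-key FE whose encryption time depends on the depth and output length of $f$, but not on its size \cite{GKPVZ13}. Bilinear maps give collusion-resistant FE for quadratic polynomials \cite{BCFG17,Wee20}. Attempts to reach all circuits by combining these tools called for new pseudorandom objects \cite{LT17,Agr19,AJLMS19}, and some of those were broken \cite{LV17,BBKK18}. Lattice-only candidates add circular-security or leakage assumptions to LWE \cite{GP21,WW21}.

\subsubsection{From Assumptions of Constant Locality}
Jain, Lin and Sahai \cite{JLS21} obtained FE and obfuscation from bilinear maps, LWE, large-field LPN, and a pseudorandom generator (PRG) in $\NC^0$ with polynomial stretch. They later removed LWE \cite{JLS22}. Ragavan, Vafa and Vaikuntanathan \cite{RVV24} replaced the PRG by LPN with constant sparsity. To our knowledge these remain the only routes from well-studied assumptions.

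\subsubsection{The Remaining Gap}
All three works need large-field LPN, and all three assume that some function of constant locality is pseudorandom with polynomial stretch. We know of no derivation of the latter from LWE, LPN or DLIN. This leaves the following question.
\begin{quote}\begin{center}
\emph{Do bilinear maps and LWE suffice for collusion-resistant functional encryption?}
\end{center}\end{quote}

\subsection{Main Result: Dispensing with Constant Locality}
We answer this question positively, under the quantitative assumptions of Section~\ref{sec:assumptions}. The main step is an obfuscator that runs in time $2^{O(\ell^\theta)}$, with $\theta<1$, on $\ell$-bit inputs. From bilinear maps and LWE, we know of no earlier obfuscator for general circuits even of size $2^{0.99\ell}$.

The price is in the level of hardness. The schemes of \cite{JLS21,JLS22} need only polynomial hardness for FE, while we need subexponential hardness and $\beta>1/2$. If we keep large-field LPN and drop only constant locality, then $\beta>1/3$ is enough.

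\subsection{Application to Witness Encryption}
LWE gives witness encryption for $\ell$-bit witnesses with encryption time about $2^{\ell/2}$ \cite{BJKPW18}. Adding bilinear maps, we bring both encryption and decryption down to $2^{O(\ell^\theta)}$. Here $\theta$ approaches $1/2$ as $\beta$ approaches $1$ (Corollary~\ref{cor:we}).

\section{Overview of Our Construction}

\subsection{The High-Level Approach: A Generator That Is Quadratic in Its Seed}
The central object is single-key FE in which encrypting is cheaper than evaluating $f$. Such a scheme can be made to output its own ciphertexts, and recursion then yields obfuscation \cite{AJ15,BV15,LPST16a}.

Garbling replaces $f$ by a function $\hat f(x;\rho)$ in which each output reads four input bits. FE for quadratic polynomials could evaluate $\hat f$ after some preprocessing, but the random string $\rho$ is longer than $f$. So we need a pseudorandom $\rho$ for which every bit of $\hat f(x;\rho)$ is a quadratic polynomial, over the field $\Z_p$ of the bilinear group, in one short vector.

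\subsection{Prior Approaches and Challenges}
In \cite{JLS21} the string $\rho$ comes from a PRG of constant degree. It is tempting to get such a PRG from the work of Bangachev, Bresler, Tiegel and Vaikuntanathan \cite{BBTV25}. Their idea is that the positions of the nonzero coefficients of a sparse equation carry entropy. A dense equation in dimension $L$ can therefore be rewritten with $k$ terms in dimension $n$, where $k\log n\approx L\log q$. Two obstacles arise.

\paragraph{Obstacle 1: The sparsity must grow.} For constant $k$, the reduction gives hardness only polynomial in $n$. Its authors point out that it therefore says nothing about the assumption of \cite{RVV24}. For growing $k$, listing all monomials of degree $k$ takes about $n^k\ge 2^L$ space, which exceeds the hardness of LWE.

\paragraph{Obstacle 2: The savings must be large.} Existing bootstrapping theorems ask for encryption cost $N^{1-\Omega(1)}$ for circuits of size $N$. We will save only a polylogarithmic factor.

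\subsection{Overview of Our Generator}

\paragraph{From dense equations to table lookups.} We use the block-sparse form of the reduction in \cite[Section 2.3]{BBTV25}, with its rerandomization of the secret. The seed is a uniformly random table $T\in\Z_q^{k\times n}$. Each output is the top bit of a noisy sum of $k$ entries, one from each row of $T$.

\paragraph{From lookups to degree $\sqrt k$.} Write the entries in binary. The sum is determined by $\log q$ counts, namely the number of ones in each bit position. Because $T$ is uniform, each count usually lies in a window of width $\tilde O(\sqrt k)$ around $k/2$. Interpolation on these windows gives a polynomial of degree $\tilde O(\sqrt k)$. This is the device by which Alman and Williams showed that the Hadamard matrix is not rigid \cite{AW17}; see also \cite{AW15}. The LWE noise rarely changes the top bit, so the polynomial can ignore it.

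With $k=L$ and $n=q$, the polynomial is a \emph{linear} function of $2^{\tilde O(\sqrt L)}$ monomials. This is far below the hardness $2^{L^\beta}$, so we can afford many more outputs than monomials.

\paragraph{Repairing the exceptions.} The polynomial is wrong on a small fraction of outputs, at positions that the encryptor knows and must hide. Jain, Lin and Sahai \cite{JLS21} met sparse errors from a different source, the noise of LPN. They cut the error vector into square matrices and factored each into two thin ones. The same remedy works here, and it is the only step that needs degree two.

\paragraph{Longer words.} With large-field LPN we can publish a masked copy of $T$, as in \cite{JLS21}, and list only monomials in the short masking key. The cost becomes $kn+2^{\tilde O(\sqrt k)}$. The trade-off between sparsity and dimension now matters: $k=L^{2/3}$ makes both terms $2^{\tilde O(L^{1/3})}$.

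\paragraph{Small savings are enough.} We run all primitives with security parameter polylogarithmic in $N$. Every overhead is then a fixed polylogarithm, while a larger modulus $q$ makes our savings any polylogarithm we like. Finding the exceptions is slow, so we hand this work to the decryptor using \cite{GKPVZ13}, in the spirit of \cite{LPST16b}.

\subsection{Organization}
Section~\ref{sec:background} lists the assumptions and imported tools, and Section~\ref{sec:results} states the results. Section~\ref{sec:construction} builds the single-key scheme, and Section~\ref{sec:parameters} fixes its constants. Section~\ref{sec:io} derives obfuscation and FE.

\section{Background on Assumptions and Functional Encryption}\label{sec:background}

Circuits have fan-in two, and their size includes inputs, coins and outputs. Two distributions are \emph{$s$-indistinguishable} if no circuit of size $2^s$ tells them apart with advantage above $2^{-s}$.

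\subsection{Our Hardness Assumptions}\label{sec:assumptions}
Each assumption asserts that there are constants $\epsilon,\delta>0$ for which the statement holds for all large parameters. Let $\chi_L$ be the discrete Gaussian of parameter $2\sqrt L$, truncated to $[-2L,2L]$.
\begin{enumerate}[leftmargin=5em]
\item[\textbf{(DLIN)}] In an efficient family of symmetric bilinear groups of $\lambda$-bit prime order $p$ with generator $g$, the tuple $(g^a,g^b,g^{ax},g^{by},g^{x+y})$ for uniform $a,b,x,y$ is $\lambda^\epsilon$-indistinguishable from uniform.
\item[\textbf{(LWE$_\beta$)}] For $L^2\le q\le 2^{L^\epsilon}$, a list of $2^{L^\beta}$ samples $(\mathbf b,\langle\mathbf b,s\rangle+e)$ is $L^\beta$-indistinguishable from uniform. Here $s,\mathbf b\in\Z_q^L$ are uniform, $e\sim\chi_L$, and $\beta<1$.
\item[\textbf{(LPN)}] For primes $p\le2^{d^\epsilon}$, a list of $2^{d^\epsilon}$ samples $(\mathbf g,\langle\mathbf g,v\rangle+e')$ is $d^\epsilon$-indistinguishable from uniform. Here $v,\mathbf g\in\Z_p^d$ are uniform, and $e'$ is uniform with probability $d^{-\delta}$ and zero otherwise.
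\end{enumerate}
The best known attacks on LWE in this range take time $2^{\tilde\Omega(L^{1-\epsilon})}$, and LWE is backed by quantum reductions from worst-case lattice problems \cite{Reg05,PRS17}. Our form of (LPN) allows more samples than that of \cite{JLS21}. We work in one of two settings.
\begin{itemize}
\item[] \textbf{Setting I.} (DLIN) and (LWE$_\beta$) hold, and $\frac1{2\beta}<\theta<1$.
\item[] \textbf{Setting II.} (DLIN), (LWE$_\beta$) and (LPN) hold, and $\frac1{3\beta}<\theta<1$.
\end{itemize}

\subsection{Definitions}
Everything depends on one large integer $\tau$. Put $N=2^{\lceil\tau^\theta\rceil}$, so that $\poly(N)=2^{o(\tau)}$. Write $X\approx Y$ if, for some constant $C$, no circuit of size $2^{2\tau}/N^C$ distinguishes $X$ from $Y$ with advantage above $N^C2^{-2\tau}$. This relation survives $\poly(N)$-time processing and hybrid arguments with $\poly(N)$ steps.

An event is \emph{rare} if its probability is at most $\poly(N)2^{-2\tau}$. We sample $\chi_L$, elements of $\Z_p$ and biased bits by circuits of size $\poly(\tau)$ with statistical error $2^{-2\tau}$, and we suppress this error.

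\begin{definition}[Encoding scheme]\label{def:enc}
An encoding scheme for a class of circuits consists of algorithms $\Setup,\Dec,\Sim$ that run in time $\poly(N)$. The output $\pp\leftarrow\Setup(f)$ includes a randomized circuit $E$, the \emph{encoder}. For all $f$ and $x$ we require:
\begin{enumerate}
\item \emph{Correctness:} $\Dec(\pp,E(x;r))=f(x)$ always.
\item \emph{Privacy:} $(\pp,E(x;r))\approx\Sim(f,f(x))$ for fresh $\pp$ and uniform $r$.
\end{enumerate}
The \emph{cost} of the scheme is the largest possible size of $E$.
\end{definition}
This is single-key public-key FE with selective simulation security, with the function key placed in $\pp$.

An \emph{obfuscator} maps a circuit to an equivalent one. It is secure if its outputs on any two equivalent circuits of the same size are indistinguishable. A public-key FE scheme is \emph{adaptively secure and collusion-resistant} if no polynomial-size adversary can distinguish encryptions of $x_0$ and $x_1$ of its choice, even while requesting keys for any circuits $f$ with $f(x_0)=f(x_1)$.

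\subsection{Imported Tools}
The first four facts hold with $\lambda=\tau^{c_0}\ge2\tau$, for a large enough constant $c_0$. Their published proofs are reductions whose time and loss are polynomial in $\lambda$ and in the sizes of the functions involved. This gives the concrete forms below, where all algorithms run in time $\poly(N)$.

\begin{fact}[Pseudorandom functions \cite{GGM86}]\label{fact:prf}
Under (LWE$_\beta$), a uniform key $K\in\bits^\lambda$ defines a string $G(K)$, of any desired length $\poly(N)$, with $G(K)\approx$ uniform. Each bit of $G(K)$ has a circuit of size $\poly(\tau)$.
\end{fact}

\begin{fact}[Local garbling \cite{Yao86,AIK06a,AIK06b}]\label{fact:re}
Under (LWE$_\beta$), there is $\Phi=\poly(\tau)$ such that every circuit $f$ of size $\poly(N)$ can be compiled to a function $\hat f(x;\rho)$ with these properties.
\begin{enumerate}
\item A decoder always recovers $f(x)$ from $\hat f(x;\rho)$.
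\item For each $x$ and uniform $\rho$, $\hat f(x;\rho)\approx$ the output of a simulator given $f$ and $f(x)$.
\item The output and $\rho$ have length at most $\Phi|f|$. Each output bit reads at most four bits of $(x,\rho)$, and each bit of $\rho$ is read by at most $\Phi$ outputs.
\end{enumerate}
\end{fact}
The construction needs a PRG in $\NC^1$, which LWE provides \cite{BPR12}. For item 3, first reduce the fan-out of $f$ to two. The encoding then consists of one gadget of size $\poly(\tau)$ per gate and input, which reads only its own coins and those of the adjacent wires.

\begin{fact}[Partially hiding quadratic FE \cite{Wee20}; see also \cite{JLS22}]\label{fact:qfe}
Under (DLIN), there is a public-key FE scheme for pairs $(P,S)$ of vectors over $\Z_p$ and functions
\[Q(P,S)=\sum_{a,a'}\varphi_{a,a'}(P)\,S_aS_{a'},\]
where the $\varphi_{a,a'}$ are arithmetic branching programs, for example explicit sums of monomials. The encryption circuit has size $(|P|+|S|)\poly(\tau)$. Decryption returns $Q(P,S)$ whenever this value lies in $\bits$. Fix $(P,S)$ and functions $Q_1,\dots,Q_M$ of total size $\poly(N)$. Then the public key, the $M$ function keys and a ciphertext are jointly $\approx$ the output of a simulator given only the functions, $P$, and the values $Q_o(P,S)$.
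\end{fact}

\begin{fact}[Succinct FE \cite{GKPVZ13}]\label{fact:succinct}
Under (LWE$_\beta$), circuits of size $\poly(N)$ and depth $\Delta\le\poly(\tau)$, with at most $5\lambda$ inputs and $M'$ outputs, have an encoding scheme of cost $M'\cdot\poly(\tau,\Delta)$.
\end{fact}
This is the scheme for one output bit, repeated independently $M'$ times. Truncating its Gaussians makes it perfectly correct.

\begin{fact}[From obfuscation to FE \cite{BNPW16,KNT18,KNTY19}]\label{fact:fe}
There is a constant $\gamma>0$ for which the following holds. Suppose that public-key encryption exists, and that circuits $C$ with $\ell=O(\log\kappa)$ inputs have a polynomially secure obfuscator with running time $2^{\gamma\ell}\poly(|C|,\kappa)$. Then adaptively secure, collusion-resistant public-key FE for all polynomial-size circuits exists.
\end{fact}
The first two references give single-key FE with sublinear encryption time. The third, building on \cite{GS16,LM16}, upgrades it. Both steps lose only polynomial factors in security.

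\subsection{Other Works}
Vardi \cite{Var26} uses tables of partial inner products, and $2^{L^\beta}$-hardness of LWE with $\beta>1/2$, to show that juntas are hard to learn. Hair and Sahai \cite{HS26} obtain witness encryption through generic groups. Our results use no idealized model.

\section{Our Contributions}\label{sec:results}

\subsection{Main Construction}
Our construction has two further integer constants $c_1,c_2$, which we choose in Section~\ref{sec:parameters}.

\begin{parameters}\label{par}
Let $L_0=(2\tau)^{1/\beta}$, $B=\tau^{c_1}$ and $\eta=1/(8B^2)$.
\begin{enumerate}
\item The word length is $w=1$ in Setting I and $w=\lceil L_0^{1/3}\rceil$ in Setting II. The sparsity is $k=\lceil L_0/w\rceil$, and the LWE dimension is $L=kw$.
\item The modulus $q=2^b$ is the least power of two with $q\ge\max(L^2,30L/\eta)$, and $n=q^w$.
\item $W=\lceil\sqrt{2k\ln(6b/\eta)}\rceil$ and $D=2Wb$.
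\item In Setting II, the LPN dimension $d=\tau^{c_2}$ satisfies $d^{-\delta}\le\eta/(6kb)$ and $d^\epsilon\ge\lambda$.
\end{enumerate}
\end{parameters}

\begin{theorem}[Compressing encodings]\label{thm:enc}
Assume Setting I or II, and let $c$ be any constant. For all large $\tau$, circuits of size at most $N$ with at most $4\lambda$ inputs have an encoding scheme of cost at most $N/\tau^c$.
\end{theorem}

\subsection{Implied Primitives}

\begin{theorem}[Obfuscation]\label{thm:io}
Assume Setting I or II. There is a perfectly correct obfuscator that, given $\kappa$ and a circuit $C$ on $\ell$ inputs, runs in time $\poly(|C|,\kappa)\cdot2^{O(\ell^\theta)}$. For some $\tau\ge\max(\ell,(\log\kappa)^{1/\theta})$, circuits of size $2^\tau$ break it with advantage at most $2^{-\tau/2}$.
\end{theorem}

\begin{corollary}[Functional encryption]\label{cor:fe}
Assume (DLIN), and (LWE$_\beta$) for some $\beta>1/2$. Then adaptively secure, collusion-resistant public-key FE for all polynomial-size circuits exists. If (LPN) also holds, any $\beta>1/3$ suffices.
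\end{corollary}

\begin{corollary}[Witness encryption]\label{cor:we}
Assume Setting I or II. Every NP relation with a verifier $V$ and $\ell$-bit witnesses has witness encryption in which encryption and decryption take time $\poly(|V|,\kappa)\cdot2^{O(\ell^\theta)}$.
\end{corollary}

\begin{center}
\begin{tabular}{|l|l|l|c|}
\hline
 & Assumptions besides DLIN & Obfuscation time & FE\\ \hline\hline
\cite{JLS22} & large-field LPN, PRG in $\NC^0$ & polynomial & yes\\ \hline
\cite{RVV24} & large-field LPN, sparse LPN & polynomial & yes\\ \hline
Setting I & LWE$_\beta$ & $2^{O(\ell^\theta)}$, $\theta>1/(2\beta)$ & yes\\ \hline
Setting II & LWE$_\beta$, large-field LPN & $2^{O(\ell^\theta)}$, $\theta>1/(3\beta)$ & yes\\ \hline
\end{tabular}
\end{center}

\subsection{Limits of the Results}
Our FE scheme runs in polynomial time, but its security is only superpolynomial, since in Setting I the hardness of the generator is quasi-polynomial in the number of monomials. The transformations of \cite{AJ15,BV15} need subexponential security. Polynomial-time obfuscation of all circuits from bilinear maps and LWE therefore remains open.

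The attacks on quadratic generators in \cite{LV17,BBKK18} need each output to be block-local or to have few monomials compared with the stretch. Our outputs are arbitrary $\Z_p$-combinations of far more monomials than the stretch.

\section{Full Construction of the Encoding Scheme}\label{sec:construction}

Fix a circuit $f$ as in Theorem~\ref{thm:enc}. Let $\hat f$ be its garbling from Fact~\ref{fact:re}, with $m\le N\Phi$ coins and $M$ outputs. Pad the output with zeros so that $B^2$ divides $M$; then $M\le N\Phi+B^2$.

From now on, $\poly(\tau)$ denotes a polynomial whose degree \emph{does not depend on $c_1$ or $c_2$}. Bounds are claimed for $\tau$ above a threshold that may depend on them. Let $\nu=kbn$ in Setting I and $\nu=d$ in Setting II, and put
\[R=(4\lambda+\nu+4kb+1)^{4D}.\]
We will use two estimates, both verified in Observation~\ref{obs:sizes}:
\begin{equation}\label{eq:sizes}
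R,\ kbn\le N^{o(1)},\qquad\qquad b,\ \log B,\ \log D,\ \log\nu,\ \log R,\ \log N\le\tau.
\end{equation}

\subsection{A Generator from Sparse Equations}
For $\sigma\in\Z_q$, let $\msb(\sigma)=1$ if $\sigma\in[q/2,q)$ and $\msb(\sigma)=0$ otherwise. The public \emph{index} $I$ consists of independent uniform $a_i\in[n]^k$ and $u_i\in\Z_q$ for $i\in[m]$. The \emph{seed} consists of a uniform table $T\in\Z_q^{k\times n}$ and independent $e_i\sim\chi_L$. The generator outputs
\begin{equation}\label{eq:gen}
\rho_i=\msb(\sigma_i+e_i),\qquad\text{where }\ \sigma_i=u_i+\sum_{j=1}^kT[j,a_i(j)]\bmod q.
\end{equation}
The next lemma is the block-sparse reduction of \cite{BBTV25}.

\begin{lemma}[Pseudorandomness]\label{lem:prg}
$(I,\rho)\approx(I,\text{uniform})$.
\end{lemma}
\begin{proof}
Take $m$ challenge samples $(\mathbf b_i,\zeta_i)\in\Z_q^L\times\Z_q$. Identify $[n]$ with $\Z_q^w$ and cut $\mathbf b_i$ into $k$ words $a_i(1),\dots,a_i(k)$. Then $a_i$ is uniform in $[n]^k$. Draw uniform $u_i$ and a uniform table $Z\in\Z_q^{k\times n}$, and output $I$ together with the bits
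\[\msb\Big(u_i+\zeta_i+\sum_jZ[j,a_i(j)]\Big).\]
Suppose that $\zeta_i=\langle\mathbf b_i,s\rangle+e_i$, and cut $s$ into words $s_1,\dots,s_k$. The table $T[j,\alpha]=\langle\alpha,s_j\rangle+Z[j,\alpha]$ is uniform and independent of $I$ and $e$, and the output bits are exactly \eqref{eq:gen}. If instead the $\zeta_i$ are uniform, then the bits are uniform and independent of $I$.

The reduction takes time $\poly(N)$ by \eqref{eq:sizes}. Since $L^\beta\ge2\tau$, $m\le2^{2\tau}$ and $L^2\le q\le 2^{L^\epsilon}$, assumption (LWE$_\beta$) applies.
\end{proof}

\subsection{Approximating the Generator by Polynomials}
For $0\le t<b$, let $T_{t,j,\alpha}$ be bit $t$ of $T[j,\alpha]$. Equation $i$ \emph{reads} the $kb$ positions $(t,j,a_i(j))$. Define
\[h_{i,t}=\sum_{j=1}^kT_{t,j,a_i(j)}\in\Z,\qquad\text{so that}\qquad\sigma_i=u_i+\sum_t2^th_{i,t}\bmod q.\]
Let $J=\Z\cap[k/2-W,k/2+W]$. Its at most $2W+1$ elements are distinct modulo $p$. Lagrange interpolation on the grid $J^b$ gives $F_i\in\Z_p[X_0,\dots,X_{b-1}]$, of degree at most $2W$ in each variable, with
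\[F_i(h)=\msb\Big(u_i+\sum_t2^th_t\Big)\qquad\text{for all }h\in J^b.\]
Its total degree is at most $D$. We now express the counts through a public vector $P$ and a secret vector $\xi\in\Z_p^\nu$.

\paragraph{Setting I.} The vector $P$ is empty and $\xi$ lists the bits of $T$. Let $\tilde h_{i,t}=h_{i,t}$, viewed as a linear form in $\xi$.

\paragraph{Setting II.} Add to the index a uniform $\mathbf g_\iota\in\Z_p^d$ for each position $\iota=(t,j,\alpha)$. Add to the seed a uniform $\xi\in\Z_p^d$ and independent LPN errors $e'_\iota$. Let
\[P_\iota=T_\iota+\langle\mathbf g_\iota,\xi\rangle+e'_\iota,\qquad\tilde h_{i,t}=\sum_{j=1}^k\big(P_{t,j,a_i(j)}-\langle\mathbf g_{t,j,a_i(j)},\xi\rangle\big).\]

\medskip
In both settings, define $\tilde\rho_i(P,\xi)=F_i(\tilde h_{i,0},\dots,\tilde h_{i,b-1})$. This polynomial depends only on the index. It has degree at most $D$ and involves at most $kb$ coordinates of $P$. Call equation $i$ \emph{good} if all of the following hold, and \emph{bad} otherwise:
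\begin{enumerate}[label=(G\arabic*)]
\item $h_{i,t}\in J$ for every $t$.
\item $\sigma_i$ has cyclic distance more than $2L$ from both $0$ and $q/2$.
\item In Setting II, $e'_\iota=0$ at every position that equation $i$ reads.
\end{enumerate}

\begin{lemma}[Approximation]\label{lem:approx}
If equation $i$ is good, then $\tilde\rho_i(P,\xi)=\rho_i$. Moreover, for every seed outside a rare set, the equations are bad independently, each with probability at most $\eta$ over the index.
\end{lemma}
\begin{proof}
For a good equation, (G3) gives $\tilde h_{i,t}=h_{i,t}$ in $\Z_p$. Then (G1) gives $\tilde\rho_i=\msb(\sigma_i)$. Since $|e_i|\le2L$, (G2) gives $\msb(\sigma_i)=\rho_i$.

For the second claim, let $\mu_t=\frac1n\sum_{j,\alpha}T_{t,j,\alpha}$. Hoeffding's inequality for these $kn$ uniform bits gives
\[\Pr\big[|\mu_t-k/2|>W/2\big]\le2e^{-nW^2/(2k)}\le2e^{-n}\le2e^{-2\tau}.\]
In Setting II, the expected number of nonzero $e'_\iota$ is at most $kbn\,d^{-\delta}\le n\eta/6$. By the Chernoff bound, the number exceeds $n\eta/3$ with probability at most $e^{-n\eta/18}$. This is at most $e^{-2\tau}$, since $n\eta\ge30L\ge60\tau$. Exclude these rare events and fix the seed.

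Whether equation $i$ is bad now depends only on $(a_i,u_i)$, which gives independence. The count $h_{i,t}$ is a sum of $k$ independent bits, and its mean is $\mu_t$. So it leaves $J$ with probability at most $2e^{-W^2/(2k)}\le\eta/(3b)$, and (G1) fails with probability at most $\eta/3$. The value $\sigma_i$ is uniform because $u_i$ is, so (G2) fails with probability at most $2(4L+1)/q\le\eta/3$. Each position is read with probability $1/n$, so (G3) fails with probability at most $\eta/3$.
\end{proof}

\subsection{Correcting the Errors}
Write $y=\hat f(x;\rho)$. Each bit $y_o$ is a multilinear polynomial over $\Z_p$ in at most four bits of $(x,\rho)$. Substituting $\tilde\rho_i$ for $\rho_i$ gives a polynomial $\tilde y_o(x,P,\xi)$ of degree at most $4D$. It involves at most $4\lambda+\nu+4kb$ variables, so it has at most $R$ monomials. We can expand it from $f$ and the index in time $\poly(N)$.

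Split the outputs into $M/B^2$ blocks and arrange each block as a $B\times B$ matrix. Thus each output $o$ has a block $\pi$, a row $r$ and a column $r'$. Let $\Gamma=2\tau\Phi$.

\begin{algo}[Preprocessing]\label{alg:pre}
The circuit $f$ and the index are fixed, and the input is $x$.
\begin{enumerate}
\item Sample a seed. Compute $P$, $\xi$, $\rho$ and $y=\hat f(x;\rho)$.
\item For each block $\pi$, form the matrix $\Delta_\pi$ with entries $y_o-\tilde y_o(x,P,\xi)\in\Z_p$. If some $\Delta_\pi$ has more than $\Gamma$ nonzero entries, output \textsf{OVERFLOW}.
\item Start with zero matrices $U_\pi,V_\pi\in\Z_p^{B\times\Gamma}$. If the $j$-th nonzero entry of $\Delta_\pi$ is at $(r,r')$, set $U_\pi[r,j]=\Delta_\pi[r,r']$ and $V_\pi[r',j]=1$.
\item Let $S$ list all monomials of degree at most $4D$ in $(x,\xi)$, including $1$, followed by all $U_\pi$ and $V_\pi$. Output $(P,S)$.
\end{enumerate}
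\end{algo}

Define
\[Q_o(P,S)=\tilde y_o(x,P,\xi)+(U_\pi V_\pi^\top)[r,r'].\]
The first term is linear in $S$, with coefficients that are explicit polynomials in $P$. After multiplying it by the coordinate $1$ of $S$, the function $Q_o$ has the form required by Fact~\ref{fact:qfe}. It depends only on $f$ and the index.

\begin{lemma}[Preprocessing]\label{lem:pre}
For every $x$, Algorithm~\ref{alg:pre} has the following properties.
\begin{enumerate}
\item If it does not overflow, then $Q_o(P,S)=y_o$ for all $o$.
\item Overflow is rare, over the index and the seed.
\item $|P|+|S|\le N\poly(\tau)/B$.
\item It has a circuit of size $\poly(N)$ and depth $\poly(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 holds because $U_\pi V_\pi^\top=\Delta_\pi$.

For item 2, fix a seed outside the rare set of Lemma~\ref{lem:approx}. A block reads at most $4B^2$ bits of $\rho$. The probability that at least $2\tau$ of the corresponding equations are bad is at most
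\[\binom{4B^2}{2\tau}\eta^{2\tau}\le(4B^2\eta)^{2\tau}=2^{-2\tau}.\]
An entry of $\Delta_\pi$ is nonzero only if its output reads the bit of a bad equation, and each bit is read by at most $\Phi$ outputs. So each block overflows with probability at most $2^{-2\tau}$. Take a union bound over the blocks.

For item 3, we have $|P|+|S|\le kbn+R+2B\Gamma(N\Phi/B^2+1)$. Now use \eqref{eq:sizes}.

For item 4, the table lookups are fixed wires, since the index is fixed. One sampling step or arithmetic operation has depth $\poly(\tau)$. Evaluate the sums and products in $\sigma_i$, $P$, $S$ and $\tilde y_o$ by balanced trees. Number the nonzero entries of each block by prefix sums of their indicators. Each entry of $U_\pi$ or $V_\pi$ is then a sum of $B$ terms selected by equality tests, and the overflow flag is an OR over the blocks. This is a constant number of stages. Each consists of trees with $\poly(N)$ leaves, hence of height $O(\tau)$.
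\end{proof}

\subsection{Short Ciphertexts}
The \emph{inner parameters} $\pp_{\mathrm{in}}$ consist of $f$, the index, a public key $\pk$ from Fact~\ref{fact:qfe}, and function keys for $Q_1,\dots,Q_M$. The \emph{inner ciphertext} $\ct$ of $x$ is an encryption under $\pk$ of the output $(P,S)$ of Algorithm~\ref{alg:pre}. It is $\bot$ in case of overflow. From $\ct\ne\bot$ one decrypts $y$ and then decodes $f(x)$.

\begin{lemma}[Inner privacy]\label{lem:inner}
For every $x$, $(\pp_{\mathrm{in}},\ct)\approx$ the output of a $\poly(N)$-time simulator given $f$ and $f(x)$.
\end{lemma}
\begin{proof}
We make four changes.
\begin{enumerate}
\item Generate $\pk$, the function keys and $\ct$ with the simulator of Fact~\ref{fact:qfe}, run on the functions, $P$ and $y=\hat f(x;\rho)$. For each index and seed without overflow, this is undetectable by item 1 of Lemma~\ref{lem:pre}. Overflow is rare.
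\item In Setting II, replace $P$ by a uniform vector. After the first change, $\xi$ and $e'$ occur only in $P$. A reduction that knows $T$ and $e$ adds the bits of $T$ to $kbn$ challenge labels, so (LPN) applies.
\item Replace $\rho$ by a uniform string. The seed now occurs only through $\rho$, so Lemma~\ref{lem:prg} applies.
\item Replace $y$ by the output of the simulator of Fact~\ref{fact:re}.
\end{enumerate}
The last distribution depends only on $f$ and $f(x)$.
\end{proof}

\subsection{A Fast Encoder}
The inner ciphertext is short, but computing it takes longer than evaluating $f$. We delegate this computation using Fact~\ref{fact:succinct}.

Let $\Psi(P,S,\omega)$ be the circuit that encrypts $(P,S)$ under $\pk$ with coins $\omega$. It has size $N\poly(\tau)/B$. Its garbling $\hat\Psi$ from Fact~\ref{fact:re} has constant depth and $N\poly(\tau)/B$ outputs. Define a circuit $H(x,K)$ as follows, with all coins taken from $G(K)$. It runs Algorithm~\ref{alg:pre} on $x$. On overflow it outputs $(1,x)$, padded with zeros. Otherwise it outputs $(0,\hat\Psi(P,S,\omega;\rho'))$.

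\begin{algo}[The encoding scheme]\label{alg:enc}\leavevmode
\begin{enumerate}
\item \emph{Setup.} Sample $\pp_{\mathrm{in}}$, which determines $H$. Run the setup of Fact~\ref{fact:succinct} on $H$ to get $\pp_{\mathrm{out}}$, with encoder $E_{\mathrm{out}}$. Publish both.
\item \emph{Encoder.} On input $x$, draw $K\in\bits^\lambda$ and output $E_{\mathrm{out}}(x,K)$.
\item \emph{Decoding.} Recover $H(x,K)$. If its flag is $1$, evaluate $f$ on $x$. Otherwise decode the garbling to get $\ct$, and recover $f(x)$ from $\ct$.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:outer}
Algorithm~\ref{alg:enc} is an encoding scheme of cost $N\poly(\tau)/B$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:prf} and Lemma~\ref{lem:pre}, $H$ has size $\poly(N)$ and depth $\poly(\tau)$. It has at most $5\lambda$ inputs and $N\poly(\tau)/B$ outputs. So Fact~\ref{fact:succinct} applies and gives the cost. Correctness holds in both branches for all coins.

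For privacy, first condition on $\pp_{\mathrm{in}}$ and $K$. Replace $\pp_{\mathrm{out}}$ and the encoding by the simulator of Fact~\ref{fact:succinct}, run on $H$ and $H(x,K)$. Now $K$ occurs only through $G(K)$, which we replace by uniform coins. Overflow is then rare. Outside that event, Fact~\ref{fact:re} lets us replace the value of $\hat\Psi$ by a simulation from $\Psi$ and $\ct$. What remains is a $\poly(N)$-time randomized function of $(\pp_{\mathrm{in}},\ct)$, and Lemma~\ref{lem:inner} simulates this pair.
\end{proof}

\section{Instantiating the Parameters}\label{sec:parameters}

\begin{observation}\label{obs:sizes}
For any constants $c_1,c_2$, the estimates \eqref{eq:sizes} hold for all large $\tau$.
\end{observation}
\begin{proof}
The numbers $B$, $1/\eta$, $q$ and $\nu$ are $\tau^{O(1)}$; for $\nu$ in Setting I, recall that $n=q$. Hence $b=O(\log\tau)$ and $D=O(\sqrt k\log^{3/2}\tau)$. It follows that
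\[\log R=O(\sqrt k\log^{5/2}\tau),\qquad\log(kbn)=O(w\log\tau).\]
In Setting I, $w=1$ and $\sqrt k=O(\tau^{1/(2\beta)})$. In Setting II, both $w$ and $\sqrt k$ are $O(\tau^{1/(3\beta)})$. By the choice of $\theta$, both logarithms are $o(\tau^\theta)=o(\log N)$. The remaining bounds follow since $\theta<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enc}]
The assumptions fix $c_0$. By Lemma~\ref{lem:outer}, the cost is at most $N\tau^{c^*}/B$ for an integer $c^*$ that does not depend on $c_1$ or $c_2$. Take $c_1=\lceil c\rceil+c^*$. Then, in Setting II, take $c_2$ large enough for item 4 of Parameter Relation~\ref{par}.
\end{proof}

\section{Obfuscation and Functional Encryption}\label{sec:io}

We use the tree construction of \cite{AJ15,BV15,LPST16a}. We include its analysis because our savings are smaller than those works assume.

Given $\kappa$ and a circuit $C$ on $\ell$ inputs, let $\tau$ be the least integer that is at least $\ell$, at least $(3\log(|C|\kappa))^{1/\theta}$, and above the constant thresholds required in the proofs. Then
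\[(|C|\kappa)^3\le N\le O\big((|C|\kappa)^3\,2^{\ell^\theta}\big).\]
Let $\mathcal U$ be a universal circuit for size $|C|$. We identify $C$ with its description.

\begin{algo}[Obfuscator]\label{alg:io}\leavevmode
\begin{enumerate}
\item Draw keys $K^0,K^1\in\bits^\lambda$ and set $A_j=C\oplus G(K^j)$ for $j\in\bits$.
\item For $x\in\bits^\ell$, define $f_\ell(j,K',x,K)=\mathcal U(A_j\oplus G(K'),x)$. Sample $\pp_\ell\leftarrow\Setup(f_\ell)$, with encoder $E_\ell$.
\item For $i=\ell-1,\dots,0$ and $x\in\bits^i$, parse $G(K)$ as $(K_0,K_1,r_0,r_1)$ and define
\[f_i(j,K',x,K)=\big(E_{i+1}(j,K',x0,K_0;r_0),\ E_{i+1}(j,K',x1,K_1;r_1)\big).\]
Sample $\pp_i\leftarrow\Setup(f_i)$, with encoder $E_i$.
\item Output $\pp_0,\dots,\pp_\ell$ and the root $E_0(0,K^0,\varnothing,K;r)$, for uniform $K$ and $r$.
\end{enumerate}
To evaluate on $x$, decode the root, keep the child named by the first bit of $x$, and repeat down to level $\ell$.
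\end{algo}

\subsection{Analysis of the Obfuscator}

\paragraph{Sizes and correctness.} Each $f_i$ has at most $1+2\lambda+\ell\le4\lambda$ inputs. We have $|f_\ell|\le|C|^2\poly(\tau)\le N$. If $|E_{i+1}|\le N/\tau^c$, then $E_{i+1}$ uses at most $N/\tau^c$ coins, and so
\[|f_i|\le2N/\tau^c+(2\lambda+2N/\tau^c)\cdot\poly(\tau).\]
The last factor is the cost of one bit of $G$ and does not depend on $c$. Fix $c$ so that the right side is at most $N$ for large $\tau$. By downward induction, Theorem~\ref{thm:enc} applies at every level. Obfuscation and evaluation take time $\poly(N)$, and evaluation always returns $C(x)$.

\paragraph{Switching the root.} Let $\Sigma=2^{2\tau}/\poly(N)$ and $\mu=\poly(N)2^{-2\tau}$ be size and advantage bounds valid for both Theorem~\ref{thm:enc} and Fact~\ref{fact:prf}. Let $t=\poly(N)$ bound the size of each reduction below.

Fix any $A_0,A_1,K^0,K^1$ such that $A_0\oplus G(K^0)$ and $A_1\oplus G(K^1)$ describe equivalent circuits. For $x\in\bits^i$, and with fresh parameters and uniform $K,r$, define
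\[X_i^j(x)=\big(\pp_i,\dots,\pp_\ell,\ E_i(j,K^j,x,K;r)\big).\]

\begin{lemma}\label{lem:tree}
Circuits of size $\Sigma-(\ell-i+1)t$ distinguish $X_i^0(x)$ from $X_i^1(x)$ with advantage at most $\mu_i=(6\cdot2^{\ell-i}-4)\mu$.
\end{lemma}
\begin{proof}
We use downward induction on $i$. For $i=\ell$, the value of $f_\ell$ is the same for both $j$. So both distributions are within advantage $\mu$ of one simulation, and $\mu_\ell=2\mu$.

Let $i<\ell$. For each $j$, condition on $\pp_{i+1},\dots,\pp_\ell$ and $K$. Replace $\pp_i$ and the encoding by $\Sim(f_i,f_i(j,K^j,x,K))$. Then replace $G(K)$ by a uniform string. These steps cost $4\mu$ in total over both values of $j$.

Each distribution is now the same efficient function of $\pp_{i+1},\dots,\pp_\ell$ and of two independently generated encodings, for the prefixes $x0$ and $x1$. Switch these from $j=0$ to $j=1$ one at a time, using the induction hypothesis. The reduction has $K^0$ and $K^1$ hardwired, and it generates the other encoding with the public circuit $E_{i+1}$. The total advantage is at most $4\mu+2\mu_{i+1}=\mu_i$.
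\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:io}]
It remains to prove security. Let $C_0$ and $C_1$ be equivalent and of equal size. Write $[C,C';j]$ for the output of Algorithm~\ref{alg:io} when $A_0$ masks $C$, $A_1$ masks $C'$, and the root encodes $(j,K^j)$. Consider the sequence
\[[C_0,C_0;0],\quad[C_0,C_1;0],\quad[C_0,C_1;1],\quad[C_1,C_1;1],\quad[C_1,C_1;0].\]
Its ends are the obfuscations of $C_0$ and $C_1$. The first and third steps change a circuit whose masking key is used nowhere else. Each costs $2\mu$ by Fact~\ref{fact:prf}. The second and fourth steps cost $\mu_0$ each, by Lemma~\ref{lem:tree} averaged over the keys.

Since $\ell\le\tau$, the total advantage is at most $16\cdot2^\ell\mu\le2^{-\tau/2}$. This holds against size $\Sigma-(\ell+2)t\ge2^\tau$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:fe}]
The bound on $\beta$ lets us choose $\theta<1$ in the relevant setting. For every constant $\gamma>0$ we have $2^{O(\ell^\theta)}=O(2^{\gamma\ell})$. Also $2^{\tau/2}$ is superpolynomial in $\kappa$, because $\tau\ge(\log\kappa)^{1/\theta}$. So the obfuscator of Theorem~\ref{thm:io} meets the hypothesis of Fact~\ref{fact:fe}. LWE supplies public-key encryption \cite{Reg05}.
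\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:we}]
Following \cite{GGHRSW13}, obfuscate the circuit that outputs the message bit on a valid witness and $\bot$ otherwise. If there is no witness, the circuits for the two messages are equivalent, and Theorem~\ref{thm:io} applies.
\end{proof}

\begin{thebibliography}{GGHRSW13}\small
\bibitem[Agr19]{Agr19} S. Agrawal. Indistinguishability obfuscation without multilinear maps: new methods for bootstrapping and instantiation. EUROCRYPT 2019.
\bibitem[AIK06a]{AIK06a} B. Applebaum, Y. Ishai, E. Kushilevitz. Cryptography in $\NC^0$. SIAM J. Comput., 2006.
\bibitem[AIK06b]{AIK06b} B. Applebaum, Y. Ishai, E. Kushilevitz. Computationally private randomizing polynomials and their applications. Comput. Complexity, 2006.
\bibitem[AJ15]{AJ15} P. Ananth, A. Jain. Indistinguishability obfuscation from compact functional encryption. CRYPTO 2015.
\bibitem[AJLMS19]{AJLMS19} P. Ananth, A. Jain, H. Lin, C. Matt, A. Sahai. Indistinguishability obfuscation without multilinear maps: new paradigms via low degree weak pseudorandomness and security amplification. CRYPTO 2019.
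\bibitem[AW15]{AW15} J. Alman, R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.
\bibitem[AW17]{AW17} J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
\bibitem[BBKK18]{BBKK18} B. Barak, Z. Brakerski, I. Komargodski, P. Kothari. Limits on low-degree pseudorandom generators. EUROCRYPT 2018.
\bibitem[BBTV25]{BBTV25} K. Bangachev, G. Bresler, S. Tiegel, V. Vaikuntanathan. Near-optimal time-sparsity trade-offs for solving noisy linear equations. STOC 2025; arXiv, November 2024.
\bibitem[BCFG17]{BCFG17} C. Baltico, D. Catalano, D. Fiore, R. Gay. Practical functional encryption for quadratic functions with applications to predicate encryption. CRYPTO 2017.
\bibitem[BJKPW18]{BJKPW18} Z. Brakerski, A. Jain, I. Komargodski, A. Passel\`egue, D. Wichs. Non-trivial witness encryption and null-iO from standard assumptions. SCN 2018.
\bibitem[BNPW16]{BNPW16} N. Bitansky, R. Nishimaki, A. Passel\`egue, D. Wichs. From Cryptomania to Obfustopia through secret-key functional encryption. TCC 2016-B.
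\bibitem[BPR12]{BPR12} A. Banerjee, C. Peikert, A. Rosen. Pseudorandom functions and lattices. EUROCRYPT 2012.
\bibitem[BSW11]{BSW11} D. Boneh, A. Sahai, B. Waters. Functional encryption: definitions and challenges. TCC 2011.
\bibitem[BV15]{BV15} N. Bitansky, V. Vaikuntanathan. Indistinguishability obfuscation from functional encryption. FOCS 2015.
\bibitem[GGHRSW13]{GGHRSW13} S. Garg, C. Gentry, S. Halevi, M. Raykova, A. Sahai, B. Waters. Candidate indistinguishability obfuscation and functional encryption for all circuits. FOCS 2013.
\bibitem[GGM86]{GGM86} O. Goldreich, S. Goldwasser, S. Micali. How to construct random functions. J. ACM, 1986.
\bibitem[GKPVZ13]{GKPVZ13} S. Goldwasser, Y. Kalai, R. Popa, V. Vaikuntanathan, N. Zeldovich. Reusable garbled circuits and succinct functional encryption. STOC 2013.
\bibitem[GP21]{GP21} R. Gay, R. Pass. Indistinguishability obfuscation from circular security. STOC 2021.
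\bibitem[GS16]{GS16} S. Garg, A. Srinivasan. Single-key to multi-key functional encryption with polynomial loss. TCC 2016-B.
\bibitem[GVW12]{GVW12} S. Gorbunov, V. Vaikuntanathan, H. Wee. Functional encryption with bounded collusions via multi-party computation. CRYPTO 2012.
\bibitem[HS26]{HS26} I. Hair, A. Sahai. Witness encryption via prime-order generic groups. arXiv:2609.18275.
\bibitem[JLS21]{JLS21} A. Jain, H. Lin, A. Sahai. Indistinguishability obfuscation from well-founded assumptions. STOC 2021.
\bibitem[JLS22]{JLS22} A. Jain, H. Lin, A. Sahai. Indistinguishability obfuscation from LPN over $\mathbb F_p$, DLIN, and PRGs in $\NC^0$. EUROCRYPT 2022.
\bibitem[KNT18]{KNT18} F. Kitagawa, R. Nishimaki, K. Tanaka. Simple and generic constructions of succinct functional encryption. PKC 2018.
\bibitem[KNTY19]{KNTY19} F. Kitagawa, R. Nishimaki, K. Tanaka, T. Yamakawa. Adaptively secure and succinct functional encryption: improving security and efficiency, simultaneously. CRYPTO 2019.
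\bibitem[LM16]{LM16} B. Li, D. Micciancio. Compactness vs collusion resistance in functional encryption. TCC 2016-B.
\bibitem[LPST16a]{LPST16a} H. Lin, R. Pass, K. Seth, S. Telang. Output-compressing randomized encodings and applications. TCC 2016-A.
\bibitem[LPST16b]{LPST16b} H. Lin, R. Pass, K. Seth, S. Telang. Indistinguishability obfuscation with non-trivial efficiency. PKC 2016.
\bibitem[LT17]{LT17} H. Lin, S. Tessaro. Indistinguishability obfuscation from trilinear maps and block-wise local PRGs. CRYPTO 2017.
\bibitem[LV17]{LV17} A. Lombardi, V. Vaikuntanathan. Limits on the locality of pseudorandom generators and applications to indistinguishability obfuscation. TCC 2017.
\bibitem[PRS17]{PRS17} C. Peikert, O. Regev, N. Stephens-Davidowitz. Pseudorandomness of Ring-LWE for any ring and modulus. STOC 2017.
\bibitem[Reg05]{Reg05} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. STOC 2005.
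\bibitem[RVV24]{RVV24} S. Ragavan, N. Vafa, V. Vaikuntanathan. Indistinguishability obfuscation from bilinear maps and LPN variants. TCC 2024.
\bibitem[Var26]{Var26} G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.
\bibitem[Wee20]{Wee20} H. Wee. Functional encryption for quadratic functions from $k$-Lin, revisited. TCC 2020.
\bibitem[WW21]{WW21} H. Wee, D. Wichs. Candidate obfuscation via oblivious LWE sampling. EUROCRYPT 2021.
\bibitem[Yao86]{Yao86} A. Yao. How to generate and exchange secrets. FOCS 1986.
\end{thebibliography}

\end{document}
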